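\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,stmaryrd}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{cstr}[equation]{Construction}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}
\newtheorem{ex}[equation]{Example}

\newcommand{\BC}{\mathbb C}
\newcommand{\BF}{\mathbb F}
\newcommand{\BG}{\mathbb G}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BW}{\mathbb W}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\CF}{\mathcal F}
\newcommand{\CH}{\mathcal H}
\newcommand{\CK}{\mathcal K}
\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}
\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}
\newcommand{\CU}{\mathcal U}
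\newcommand{\CV}{\mathcal V}
\newcommand{\m}{\mathfrak m}
\newcommand{\gl}{\mathrm{gl}}
\newcommand{\MF}{\mathrm{MF}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\BPn}[1]{BP\langle #1\rangle}
\newcommand{\CPinf}{\mathbb{CP}^\infty}
\newcommand{\ce}{\coloneqq}
\newcommand{\lb}{\llbracket}
\newcommand{\rb}{\rrbracket}

\title{The kernel of the Rezk logarithm on Morava $E$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $E$ be a Morava $E$-theory of height $n$ over an algebraically closed field of characteristic $p$. We show that Rezk's logarithm $\gl_1E\to E$ is surjective on homotopy groups, and that a class lies in its kernel precisely when it extends over the truncated Brown-Peterson spectrum $\BPn{n-1}$. The one exception is in degree zero at $p=2$, where the obstruction to extending is an explicit sign. At height 2 we deduce that modular units and roots of unity generate a dense subgroup of the kernel on $(E^0)^\times$. Moreover, a modular form that is invertible in $E^0$ has logarithm zero if and only if it has no zeros on the upper half plane. This removes both hypotheses from a vanishing theorem of Zhu and provides a converse.
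\end{abstract}

\section{Introduction}

Logarithms on the units of a commutative ring spectrum were constructed by Rezk \cite{log} from the Bousfield-Kuhn functors. For a Morava $E$-theory $E$ of height $n$ at a prime $p$, the logarithm is a map of spectra $\ell\colon\gl_1E\to E$. Rezk expressed it through the power operations of Ando \cite{Ando95}, and hence through Hecke operators. Its kernel enters the work of Ando, Hopkins, and Rezk on string orientations, where Eisenstein series supply elements of the kernel in positive degrees \cite{AHR}.

In degree zero and at height 2, the kernel was studied by Zhu \cite{Zhu}. He defines a ring homomorphism $\beta$ from modular forms of level $\Gamma_1(N)$ to $E^0$. He proves that $\ell(\beta(f))=0$ whenever $f$ is an invertible modular form with trivial Nebentypus character and vanishing Serre derivative \cite[Theorem 4.13]{Zhu}. For $f$ of weight $w$, the last condition says that $f^{12}$ is a constant multiple of $\Delta^w$. Modulo constants, these forms thus make up a group of rank one. This leaves open what the rest of the kernel is, and what should replace modular forms at other heights.

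In this paper we describe the kernel at every height, at every prime, and in every degree. Let the residue field of $E$ be algebraically closed. Theorem \ref{thm:main} states that
\[
 [\Sigma^j\BPn{n-1},\,\gl_1E]\longrightarrow\pi_j\,\gl_1E\xrightarrow{\ \ell\ }\pi_jE\longrightarrow0
\]
is exact for all $j\ge0$, unless $p=2$ and $j=0$. In that case the image of the first map has index two in the kernel, and we identify it. Informally, the logarithm at height $n$ kills exactly the units that come from height $n-1$.

At height 2, the spectrum $\BPn1$ is a summand of $p$-local connective $K$-theory, and a map from it to $\gl_1E$ yields a norm-coherent function on the formal group. In Section \ref{sec:two} we approximate such functions by elliptic functions. It follows that the kernel on $(E^0)^\times$ is the closure of the group generated by roots of unity and the invertible modular forms of levels prime to $p$ (Theorem \ref{thm:dense}). We also determine which individual modular forms lie in the kernel (Theorem \ref{thm:forms}). Neither the Serre derivative nor the Nebentypus character plays a role.

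The proof of Theorem \ref{thm:main} occupies Sections \ref{sec:image}--\ref{sec:kernel}. Section \ref{sec:image} shows that $\ell$ is surjective. This combines the cofreeness theorem of Burklund, Schlank, and Yuan \cite{BSY} and Rezk \cite{cofree} with an argument of Kuhn \cite{Kuhn}. Section \ref{sec:modules} attaches a $BP_*$-module to the fiber of $\ell$ and bounds its Koszul homology, using the Hopf ring of Ravenel and Wilson \cite{RW}. Section \ref{sec:kernel} turns this bound into the vanishing of obstruction groups. The estimate needed there is a variant of the one behind the uniqueness theorem of Angeltveit and Lind for $\BPn n$ \cite{AL,Lee}.

Two earlier results are close in spirit. Maps from $H\BZ$ to $\gl_1E$, the strict units, are computed in \cite{BSY}; at height 1 this accounts for the kernel. Kuhn compares the $K(n)$-homology of a highly connected cover of $\Omega^\infty X$ with that of a free commutative algebra, and finds that the difference depends on the localization $L^f_{n-1}X$ \cite[Section 2]{Kuhn}.

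\subsection{Conventions}

We fix a prime $p$, an integer $n\ge1$, and a formal group of height $n$ over an algebraically closed field $k$ of characteristic $p$. Its Morava $E$-theory is $E$. For $j>0$ we identify $\pi_j\,\gl_1E$ with $\pi_jE$ by $1+y\mapsto y$. We regard $BP$ as an associative ring spectrum \cite{BM} and fix a $p$-typical orientation $BP\to E$. The following symbols are used throughout.
\begin{center}
\begin{tabular}{ll}
 $R$, $\m$ & the ring $E^0\cong\BW(k)\lb u_1,\dots,u_{n-1}\rb$ and its maximal ideal\\
 $\BG$, $u$ & the formal group of $E$ and a coordinate on it\\
 $\nu_i$ & $(p^i-1)/(p-1)$\\
 $A$ & $BP_*=\BZ_{(p)}[v_1,v_2,\dots]$, with Hazewinkel generators and $v_0=p$\\
 $|v_i|$ & the degree $2p^i-2$\\
 $I_i$ & the ideal $(v_0,\dots,v_{i-1})$\\
 $Y$ & $\BPn{n-1}=BP/(v_n,v_{n+1},\dots)$
\end{tabular}
\end{center}

\section{From power operations to the image of the logarithm}
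\label{sec:image}

This section recalls Rezk's formula and draws two consequences from it. The logarithm is the identity modulo $\m$ in high degrees, and it is surjective in all nonnegative degrees.

\subsection{Rezk's formula}

Let $D$ be the $R$-algebra carrying the universal full Drinfeld level structure on $\BG$. Each finite subgroup $H\subset(\BQ_p/\BZ_p)^n$ determines a subgroup of $\BG_D$ and a natural ring homomorphism $\psi_H\colon E^0X\to D\otimes_RE^0X$ \cite{Ando95,AHS}. On a point, $\psi_H\colon R\to D$ classifies $\BG/H$, and $\psi_H(a)\equiv a^{\#H}$ modulo the maximal ideal of $D$. On $\CPinf$, the operation is pullback along the isogeny
\[
 \Psi_H\colon\BG_D\to\psi_H^*\BG
\]
which has kernel $H$ and deforms a power of Frobenius. Thus on $\pi_{2m}E=R\,du^m$ we have
\begin{equation}\label{alpha}
 \psi_H(a\,du^m)=\alpha_H^m\,\psi_H(a)\,du^m
\end{equation}
where $\alpha_H$ is a unit multiple of $\prod_{0\ne Q\in H}u(Q)$.

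For a unit $x$, set
\[
 \rho(x)\ce\prod_{r=0}^n\ \prod_{\substack{pH=0\\ \#H=p^r}}\psi_H(x)^{(-1)^rp^{(r-1)(r-2)/2}}.
\]
By \cite[Theorem 1.11]{log} there is an operation $M$ such that
\begin{equation}\label{rezk}
 \rho(x)=1+pM(x)\qquad\text{and}\qquad
 \ell(x)=\sum_{r\ge1}(-1)^{r-1}\frac{p^{r-1}}r\,M(x)^r=\frac1p\log\rho(x).
\end{equation}
Rezk proves this by identifying a universal class in $E_0^\wedge\Omega^\infty S^0$, so \eqref{rezk} holds for the units in $\pi_0$ of any $K(n)$-local commutative $E$-algebra. The usual logarithm is injective on $1+pR$ for odd $p$, and on $1+4R$ for $p=2$. Hence for $x\in R^\times$
\begin{equation}\label{sign}
 \ell(x)=0\iff
 \begin{cases}\rho(x)=1&\text{if $p$ is odd,}\\ \rho(x)=\pm1&\text{if $p=2$.}\end{cases}
\end{equation}

\begin{lem}\label{lem:modm}
 For $m\ge\nu_n$, the logarithm induces an endomorphism of $\pi_{2m}E/\m$. It is the identity if $m>\nu_n$, and its kernel has at most $p$ elements if $m=\nu_n$.
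\end{lem}

\begin{proof}
 Applied to $S^{2m}$, the formulas \eqref{alpha} and \eqref{rezk} give
 \[
  \ell(a\,du^m)=\sum_{r=0}^n(-1)^rp^{r(r-3)/2}\sum_{\substack{pH=0\\ \#H=p^r}}\alpha_H^m\,\psi_H(a)\,du^m.
 \]
 Specialize along a local $\BW(k)$-algebra map $R\to\BW(k)$, extended to a map from $D$ to the integers of an algebraic closure of $\BW(k)[1/p]$. Give $p$ valuation 1. The nonzero $p$-torsion points become the roots of an Eisenstein polynomial of degree $p^n-1$, so $\alpha_H$ has valuation $\nu_r/\nu_n$. The coefficient of $\psi_H(a)$ then has valuation $m\nu_r/\nu_n+r(r-3)/2$. This is positive for $r\ge2$, and it equals $m/\nu_n-1$ for $r=1$. Modulo $\m$ the map is therefore $a\mapsto a-ca^p$ for some $c\in k$, with $c=0$ if $m>\nu_n$.
\end{proof}

\subsection{Surjectivity}

Let $P$ be the free $K(n)$-local commutative $E$-algebra on a class $y$ of even degree $j$. Its homotopy is even and pro-free over $\pi_*E$ \cite{cong}. The ring $\CH\ce\pi_0P/\m$ is a direct sum $\bigoplus_d\CH_d$, where the summand of weight $d$ comes from the $d$'th extended power. An element of $\pi_jE$ gives a map $P\to E$. The cofreeness theorem (\cite[Theorem 3.4]{BSY}, \cite{cofree}), together with the periodicity of $E$, says that the resulting function
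\begin{equation}\label{cofree}
 \pi_jE\to\Hom_{k\text{-alg}}(\CH,k)
\end{equation}
is a bijection.

\begin{prop}\label{prop:onto}
 The map $\ell\colon\pi_j\,\gl_1E\to\pi_jE$ is surjective for every $j\ge0$. So is $\rho\colon R^\times\to1+pR$.
\end{prop}

\begin{proof}
 We may take $j$ even. On $K(n)$-local commutative $E$-algebras, $P$ corepresents $\pi_j(-)$. The functor $\pi_j\,\gl_1(-)$ is corepresented by $P'\ce P$ if $j>0$, and by $P'\ce L_{K(n)}P[(1+y)^{-1}]$ if $j=0$. Accordingly $\CH'\ce\pi_0P'/\m$ is $\CH$ or $\CH[(1+y)^{-1}]$. By the Yoneda lemma and the K\"unneth isomorphism, $\CH$ and $\CH'$ are commutative Hopf algebras, and $\ell$ gives a Hopf algebra map $\lambda\colon\CH\to\CH'$.

 We check that $\lambda$ is injective, following \cite{Kuhn}. Let $P_{\le d}$ be the truncation of $P$ to weights at most $d$. The map $P\to P_{\le d}$ factors through $P'$. The algebra $P_{\le1}$ is a trivial square-zero extension of $E$. On its augmentation ideal the shift by 1 is an infinite loop map, so $\ell$ is the identity there. Hence $\ell(1+y)=y+y'$ in $P_{\le d}$, with $y'$ of weight at least 2. A power operation of weight $d$ takes the same value on $y+y'$ as on $y$, because the other terms have weight greater than $d$. Now let $z\in\CH$ be nonzero, with lowest component $z_d\in\CH_d$. Then $\lambda(z)$ maps to $z_d$ in $\pi_0P_{\le d}/\m$, and so $\lambda(z)\ne0$.

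 An inclusion of commutative Hopf algebras over a field is faithfully flat \cite[14.1]{Waterhouse}. The algebra $\CH'$ is the union of a sequence of Hopf subalgebras starting with $\lambda(\CH)$, each finitely generated over the one before. By the Nullstellensatz, every $k$-point of $\CH$ extends step by step to $\CH'$. In view of \eqref{cofree}, this proves that $\ell$ is surjective.

 The operation $M$ is a natural homomorphism from the units to $\pi_0(-)$ with the group law $a+b+pab$. Indeed, $\rho$ is multiplicative and the universal example is torsion-free. By \eqref{rezk}, $M$ agrees with $\ell$ on $1+y\in\pi_0P_{\le1}$. The same argument therefore shows that $M\colon R^\times\to R$ is surjective.
\end{proof}

Let $\CU$ be the fiber of the reduction map $\gl_1E\to Hk^\times$. Thus $\pi_0\CU=1+\m$, and $\CU$ is $p$-complete. As $k^\times$ is uniquely $p$-divisible, there is a unique splitting
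\begin{equation}\label{split}
 \gl_1E\simeq Hk^\times\times\CU.
\end{equation}
The first factor consists of the Teichm\"uller lifts, and $\ell$ vanishes on it. Define $\CF$ by the fiber sequence
\begin{equation}\label{fiber}
 \CF\to\CU\xrightarrow{\ \ell\ }\tau_{\ge0}E.
\end{equation}
By Proposition \ref{prop:onto}, $\CF$ is a connective $p$-complete spectrum with even homotopy, and $\pi_*\CF$ is the kernel of $\ell$ on $\pi_*\CU$.

\section{From the spectrum of units to modules over $BP_*$}
\label{sec:modules}

For a connective $p$-local spectrum $X$ with even homotopy, put
\[
 B(X)\ce\bigoplus_{j\ge0}\,[\Sigma^jBP,X].
\]
This is an $A$-module, where $a\in A$ acts by precomposition with multiplication by $a$. Since $BP$ has only even cells, $B(X)$ is even, and the map $B(X)\to\pi_*X$, $f\mapsto f_*(1)$, is surjective. In particular \eqref{fiber} gives a short exact sequence
\begin{equation}\label{ses}
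 0\to B(\CF)\to B(\CU)\to B(\tau_{\ge0}E)\to0.
\end{equation}
Our aim here is to bound the Koszul homology of $B(\CF)$ with respect to $v_0,\dots,v_{n-1}$.

\subsection{An unstable congruence}

The basepoint components of $\Omega^\infty\CU$ and $\Omega^\infty E$ agree. The next lemma says that, in a range, this space already determines the action of $v_i$. Arguments of this kind go back to \cite{RW,BJW}.

\begin{lem}\label{lem:unstable}
 Let $X$ be $\CU$ or $\tau_{\ge0}E$. If $m>\nu_i$, then every $f\colon\Sigma^{2m}BP\to X$ satisfies
 \[
  f_*(v_i)\equiv v_i\cdot f_*(1)\mod I_i\,\pi_*E.
 \]
\end{lem}

\begin{proof}
 The case $i=0$ is clear, so let $i\ge1$. Write $\underline{BP}_{\,2m}=\Omega^\infty\Sigma^{2m}BP$. Let $Q$ be the module of $*$-indecomposables of the Hopf ring $BP_*\underline{BP}_{\,2*}$. We write the $\circ$-product by juxtaposition and denote $\circ$-multiplication with $[v_l]$ by $w_l$, so that $w_0=p$ on $Q$. In $Q\lb s\rb$ the main relation \cite[Theorem 3.8]{RW} reads
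 \[
  b\big([p]_v(s)\big)=[p]_w\big(b(s)\big),\qquad b(s)=b_1s+b_2s^2+\cdots
 \]
 where $[p]_v$ is the $p$-series of $BP$, and $[p]_w$ is obtained from it by replacing each $v_l$ with $w_l$. We have $[p]_v(s)\equiv v_is^{p^i}$ modulo $(I_i,s^{p^i+1})$. The coefficients of $s^{p^i}$ thus give
 \begin{equation}\label{RW}
  w_ib_1^{p^i}-v_ib_1\in I_iQ+(w_0,\dots,w_{i-1})Q.
 \end{equation}
 We claim that $b_1^{\nu_i-1}(w_ib_1^{p^i}-v_ib_1)\in I_iQ$. By induction, $w_lb_1^{\nu_{l+1}-1}\in I_{l+1}Q$ for $1\le l<i$. Multiplying \eqref{RW} by $b_1^{\nu_i-1}$ then proves the claim.

 Multiplication by $b_1$ is the double suspension, which kills decomposables. For $m>\nu_i$ we therefore have
 \[
  b_1^{m+p^i-1}[v_i]\equiv v_i\,b_1^m\mod I_i\,BP_*\underline{BP}_{\,2m}.
 \]
 Here $b_1^{m+p^i-1}[v_i]$ and $b_1^m$ are the Hurewicz images of $v_i$ and 1. After shifting the basepoint if $X=\CU$, the map $\Omega^\infty f$ is a class in $\widetilde E^0\underline{BP}_{\,2m}$. Pairing the congruence with this class gives the lemma.
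\end{proof}

\subsection{Koszul homology}

For a graded $A$-module $B$, let $H_r(I_i;B)_j$ be the $r$'th homology, in internal degree $j$, of the Koszul complex $B\otimes\Lambda[\epsilon_0,\dots,\epsilon_{i-1}]$ with $d\epsilon_l=v_l$ and $|\epsilon_l|=|v_l|$.

\begin{prop}\label{prop:koszul}
 For $j\ge2\nu_n$, the group $H_r\big(I_n;B(\CF)\big)_j$ vanishes unless $r=0$ and $j=2\nu_n$. In that case it has at most $p$ elements.
\end{prop}

\begin{proof}
 Let $X$ be $\CU$ or $\tau_{\ge0}E$, and write $B=B(X)$. Let $\Fil^d\subset B_j$ consist of the maps that vanish on the cells of $BP$ of dimension less than $d$. By evenness this filtration is complete and separated. Let $r_\alpha$ be the Quillen operation dual to the monomial $t^\alpha\in BP_*BP$. Modulo $\Fil^{d+1}$, each element of $\Fil^d$ is a sum $\sum_{|t^\alpha|=d}f_\alpha\circ r_\alpha$. The values $(f_\alpha)_*(1)$ identify $\Fil^d/\Fil^{d+1}$ with $\bigoplus_{|t^\alpha|=d}\pi_{j+d}X$.

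 We prove the following by induction on $i\le n$. For even $j\ge\max(2,2\nu_i)$, the induced filtration of $(B/I_iB)_j$ is complete and separated, and its $d$'th graded piece is
 \begin{equation}\label{gr}
  \bigoplus_{|t^\alpha|=d}(\pi_*E/I_i)_{j+d}.
 \end{equation}
 We have just seen this for $i=0$. Assume it for some $i<n$, and let $j\ge2\nu_{i+1}$. Then $j-|v_i|\ge2\nu_i+2$. Consider
 \begin{equation}\label{vi}
  v_i\colon(B/I_iB)_{j-|v_i|}\to(B/I_iB)_j.
 \end{equation}
 The ideal $I_i$ is invariant, and $\eta_R(v_i)\equiv v_i$ modulo $I_i$. By the Cartan formula, the operations $r_\alpha$ therefore preserve $I_iB$ and commute with $v_i$ on $B/I_iB$. Also, $v_i$ lowers filtration on $B$ by at most $|v_i|$, so it may be computed term by term on the sums $\sum f_\alpha\circ r_\alpha$. Hence \eqref{vi} preserves filtrations. By Lemma \ref{lem:unstable}, it acts on the graded pieces \eqref{gr} as multiplication by $v_i$ on $\pi_*E/I_i$, which is injective. It follows that \eqref{vi} is injective and strict. Its cokernel is then complete and separated, with the required graded pieces. This completes the induction.

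 The injectivity of \eqref{vi} and the long exact sequences of Koszul homology show, again by induction on $i$, that $H_r(I_i;B)_j=0$ for $r>0$ and $j\ge2\nu_i$. Now apply this to \eqref{ses} with $j\ge2\nu_n$. We find that $H_r\big(I_n;B(\CF)\big)_j$ vanishes for $r>0$, and that for $r=0$ it is the kernel of
 \[
  \ell\colon\big(B(\CU)/I_n\big)_j\to\big(B(\tau_{\ge0}E)/I_n\big)_j.
 \]
 On the graded pieces \eqref{gr}, this map is given by $\ell$ on $\pi_{j+d}E/\m$. Lemma \ref{lem:modm} finishes the proof.
\end{proof}

\section{Kernels of logarithms at arbitrary height}
\label{sec:kernel}

We now extend classes in $\pi_*\CF$ over $Y$. The obstructions lie in Ext groups from $BP_*Y$ to $B(\CF)$. We first estimate these for a linearized form of $BP_*Y$, and then pass to the actual groups by a filtration.

\subsection{Bounding the obstruction groups}

Let $S\ce\BF_p[x_0,\dots,x_{n-1}]$ with $|x_i|=|v_i|$. Consider the Koszul complex
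\[
 \CK\ce S[t_1,t_2,\dots]\otimes\Lambda[\tau_n,\tau_{n+1},\dots],\qquad
 d\tau_m=g_m\ce\sum_{i=0}^{n-1}x_i\,t_{m-i}^{p^i}.
\]
The generators $t_l$ and $\tau_l$ have internal degree $|v_l|$, and we give them \emph{weight} $p^l$. Then $\CK$ is the direct sum of its weight pieces $\CK(w)$, each a finite complex of finite free $S$-modules.

The complex $\CK$ corresponds under Koszul duality to $H_*(Y;\BF_p)$ with its action of the first $n$ Milnor primitives. For the classes of odd total degree, bounds like the following are proved in \cite{AL,Lee}. We need all $s>0$, and we give a direct proof.

\begin{lem}\label{lem:graded}
 For $s>0$, the groups $H^s\Hom_S(\CK(w),S)$ vanish in internal degrees $\ge-|v_n|$, except for one copy of $\BF_p$ with $s=1$ and $w=p^n$, in degree $-|v_n|$.
\end{lem}

\begin{proof}
 If $w<p^n$, no $\tau_m$ occurs. If $w=p^n$, the only generator of positive homological degree is $\tau_n$. Its dual spans $H^1\cong S/(x_0,\dots,x_{n-1})$, and this is the exception. Assume from now on that $w>p^n$, and put
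 \[
  \kappa\ce|v_n|-\sum_{i<n}|v_i|.
 \]
 We use graded local duality over $S$, with the polynomial degree as an auxiliary grading. It reduces the lemma to showing that the local cohomology $H^j_{(x)}\big(\CK(w)\big)$ lies in degrees $>\kappa$ for $j<n$.

 Every monomial of weight $w$ in the $t_l$ and $\tau_l$ has degree at least
 \begin{equation}\label{monomial}
  2w(1-1/p)>|v_n|-|v_{n-1}|\ge\kappa.
 \end{equation}
 So $\CK(w)$ itself lies in degrees $>\kappa$. Let $U\subset\operatorname{Spec}S$ be the complement of the origin. At a point of $U$, let $i$ be least with $x_i\ne0$. Up to a unit, $g_m$ is there monic in $t_{m-i}$ and otherwise involves only earlier variables. The $g_m$ thus form a regular sequence on every fiber. Hence $\CK(w)|_U$ resolves a vector bundle $\CV(w)$, the weight-$w$ part of
 \[
  \CV\ce\CO_U[t_1,t_2,\dots]/(g_n,g_{n+1},\dots).
 \]
 By the long exact sequence of local cohomology, it remains to prove that
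 \begin{equation}\label{goal}
  H^j\big(U,\CV(w)\big)\text{ lies in degrees $>\kappa$ for $j<n-1$.}
 \end{equation}
 This is vacuous for $n=1$, so let $n\ge2$.

 Call a graded vector bundle on $U$ \emph{$\mu$-positive} if it has a locally split right resolution $L^0\to L^1\to\cdots$ by finite free modules generated in degrees $\ge\mu$. We have $H^0(U,\CO_U)=S$, and $H^j(U,\CO_U)=0$ for $0<j<n-1$. So the cohomology $H^j$ of a $\mu$-positive bundle lies in degrees $\ge\mu$ for $j<n-1$. The tensor product of a $\mu$-positive and a $\mu'$-positive bundle is $(\mu+\mu')$-positive.

 Let $T^e(-)$ be the degree-$e$ part of the symmetric algebra modulo $p$'th powers. If $\CP$ is $\mu$-positive, then $T^e\CP$ is $e\mu$-positive. To see this, pass from $L^\bullet$ to a cosimplicial module by the Dold-Kan correspondence and apply $T^e$ termwise. Locally $\CP\to L^\bullet$ is a cosimplicial homotopy equivalence, and any functor preserves these.

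 For $m\ge1$, let $F_m$ be the free $\CO_U$-module on the elements $t_l^{p^{m-l}}$ with $1\le l\le m$. Let $G_m\subset F_m$ be spanned by the $g_l^{p^{m-l}}$ with $n\le l\le m$. By the triangular form above, these are independent on every fiber. So $\CP_m\ce F_m/G_m$ is a vector bundle of rank $\min(m,n-1)$. With the $p$'th power map, $\bigoplus_m\CP_m$ is an abelian restricted Lie algebra, and $\CV$ is its restricted enveloping algebra. By the Poincar\'e-Birkhoff-Witt theorem, $\CV(w)$ has a finite filtration with quotients
 \begin{equation}\label{PBW}
  \bigotimes_mT^{e_m}\CP_m,\qquad\sum_me_mp^m=w.
 \end{equation}

 For $m<n$ the bundle $\CP_m$ is free on generators of positive degree. For $m\ge n$ we have
 \[
  \CP_m\cong(\Lambda^{n-2}\CP_m)^\vee\otimes\det\CP_m.
 \]
 Since $|g_l|=|t_l|$, the determinant is free on a generator of degree $\sum_{l=1}^{n-1}(2p^m-2p^{m-l})$. The bundle $\Lambda^{n-2}\CP_m$ has the standard finite left resolution with terms $\Gamma^sG_m\otimes\Lambda^{n-2-s}F_m$, where $\Gamma^s$ denotes divided powers. These terms are free on generators of degree at most $(n-2)(2p^m-2)$. Dualizing, we see that $\CP_m$ is $\mu_m$-positive for
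 \[
  \mu_m\ce\sum_{l=1}^{n-1}(2p^m-2p^{m-l})-(n-2)(2p^m-2)=2p^{m-n+1}(p^{n-1}-\nu_{n-1})+2(n-2).
 \]
 Observe that $0<\kappa=\mu_n<\mu_{n+1}<\cdots$.

 Consider a quotient \eqref{PBW}. If $e_m=0$ for all $m\ge n$, it is free on generators of degree $>\kappa$ by \eqref{monomial}. Otherwise it has a factor with $m\ge n$, and it is not $\CP_n$ alone because $w>p^n$. It is then $\mu$-positive for some $\mu>\kappa$. This proves \eqref{goal}.
\end{proof}

The sequence $\eta_R(v_n),\eta_R(v_{n+1}),\dots$ is regular in $BP_*BP=A[t_1,t_2,\dots]$, with quotient $BP_*Y$. Hence
\[
 \CL\ce A[t_1,t_2,\dots]\otimes\Lambda[\tau_n,\tau_{n+1},\dots],\qquad d\tau_m=\eta_R(v_m),
\]
is a free resolution of $BP_*Y$ over $A$. Let $\overline\CL$ be its quotient by the subcomplex $A\cdot1$. A cochain has internal degree $j$ if it raises degree by $j$.

\begin{prop}\label{prop:ext}
 For $s\ge1$ and $j\ge0$, the group $H^s\Hom_A\big(\overline\CL,B(\CF)\big)_j$ vanishes unless $(p,s,j)=(2,1,0)$. In that case it has at most two elements.
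\end{prop}

\begin{proof}
 Write $B=B(\CF)$ and $A[x]=A[x_0,\dots,x_{n-1}]$. Let $x_i$ act on $B$ as $v_i$. Recall that
 \[
  \eta_R(v_m)\equiv\sum_{i=0}^mv_i\,t_{m-i}^{p^i}\mod(v_0,v_1,\dots)^2
 \]
 with $t_0=1$ \cite[Sections 4.3--4.4]{Ravenel}. For $m\ge n$ we can thus choose homogeneous polynomials $g_m+h_m\in A[x][t_1,t_2,\dots]$ that specialize to $\eta_R(v_m)$ under $x_i\mapsto v_i$, with
 \[
  h_m\in(x_0,\dots,x_{n-1})^2+(v_n,v_{n+1},\dots).
 \]
 Let $\CL'$ be their Koszul complex modulo $A[x]\cdot1$. Then $\Hom_A(\overline\CL,B)=\Hom_{A[x]}(\CL',B)$.

 Since $\CF$ is $p$-complete, each $B_j$ is derived $p$-complete. That is, $x_0-p$ is injective on $B_j\lb x_0\rb$ with cokernel $B_j$. Forming power series degreewise, we obtain a finite resolution
 \[
  B'\ce B[x_1,\dots,x_{n-1}]\lb x_0\rb\otimes\Lambda[\epsilon_0,\dots,\epsilon_{n-1}],\qquad d\epsilon_i=v_i-x_i,
 \]
 of the $A[x]$-module $B$. So we may compute with the total complex $C\ce\Hom_{A[x]}(\CL',B')_j$.

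 As $B$ is bounded below, each term of $C$ is a product of homogeneous pieces of $B$, indexed by symbols $(t^\alpha\tau_J)^*\,x^\gamma\epsilon_I$. Put $c\ce|v_n|-1$, and assign to such a symbol the filtration
 \[
  |t^\alpha|+\sum_{m\in J}\big(|v_m|-c\big)+\sum_{i<n}\gamma_i\big(c-|v_i|\big).
 \]
 The quantities in parentheses are positive. We thus get a complete and separated decreasing filtration of $C$, indexed by the nonnegative integers, with finitely many symbols in each graded piece. The terms of the differential change filtration as follows.
 \begin{itemize}
  \item The term $\epsilon_i\mapsto v_i$ preserves it, and $\epsilon_i\mapsto-x_i$ raises it.
  \item A monomial $a\,x^\delta t^\beta$ of $g_m+h_m$, with $a\in A$, changes it by $|a|+c\,(\delta_0+\dots+\delta_{n-1}-1)$, by homogeneity. This is zero for the monomials of $g_m$. It is positive for those of $h_m$, since either $\sum\delta_i\ge2$ or $|a|\ge|v_n|$.
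 \end{itemize}
 The associated graded complex is therefore the degree-$j$ part of a tensor product over $\BZ$. One factor is the Koszul complex of $B$ for $v_0,\dots,v_{n-1}$. The other is a complex of free abelian groups whose reduction modulo $p$ is $\bigoplus_{w>0}\Hom_S(\CK(w),S)$. The groups $H_r(I_n;B)$ are $\BF_p$-vector spaces. Hence $H^s$ of the associated graded complex has a finite filtration by subquotients of the degree-$j$ parts of
 \[
  \bigoplus_{w>0}H^{s+r}\Hom_S(\CK(w),S)\otimes_{\BF_p}H_r(I_n;B),\qquad0\le r\le n.
 \]
 By Lemma \ref{lem:graded} and Proposition \ref{prop:koszul}, these groups lie in degrees at most
 \[
  2\nu_n-|v_n|=-2(p-2)\nu_n.
 \]
 This degree is reached only when $s=1$ and $r=0$, and then by a group with at most $p$ elements. Since the filtration is complete and separated, the proposition follows.
\end{proof}

\subsection{Extending over $\BPn{n-1}$}

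We say that a class in $\pi_jX$ \emph{extends over $Y$} if it is the restriction of a map $\Sigma^jY\to X$ along the unit of $Y$.

\begin{thm}\label{thm:main}
 Let $E$ be a Morava $E$-theory of height $n\ge1$ over an algebraically closed field of characteristic $p$. If $j\ge0$ and $(p,j)\ne(2,0)$, then the sequence
 \[
  [\Sigma^j\BPn{n-1},\,\gl_1E]\longrightarrow\pi_j\,\gl_1E\xrightarrow{\ \ell\ }\pi_jE\longrightarrow0
 \]
 is exact. At every prime, the sequence
 \[
  [\BPn{n-1},\,\gl_1E]\longrightarrow(E^0)^\times\xrightarrow{\ \rho\ }1+pE^0\longrightarrow1
 \]
 is exact. At $p=2$, the kernel of $\rho$ has index two in the kernel of $\ell$ on $(E^0)^\times$.
\end{thm}

There are two inclusions to prove. The following lemma shows that classes which extend lie in the stated kernels. The reverse inclusion will come from Proposition \ref{prop:ext}.

\begin{lem}\label{lem:easy}
 If $x\in\pi_j\,\gl_1E$ extends over $Y$, then $\ell(x)=0$. If moreover $j=0$, then $\rho(x)=1$.
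\end{lem}

\begin{proof}
 The spectrum $Y$ is $K(n)$-acyclic, so any map from $\Sigma^jY$ to a $K(n)$-local spectrum is null. This gives the first statement, and by \eqref{sign} also the second when $p$ is odd.

 Let $p=2$, and put $Z\ce L_{K(n)}(E\wedge\Sigma^\infty_+\Omega^\infty Y)$. The tautological unit $[1]\in\pi_0Z$ extends to a map $Y\to\gl_1Z$, so $\ell([1])=0$. By \eqref{rezk} we have $\ell\equiv M-M^2$ modulo 2. Thus $M([1])$ is idempotent in $\pi_0Z/\m$.

 By Wilson's theorems \cite{Wilson}, $\Omega^\infty Y$ is an $H$-space retract of $\Omega^\infty BP$, and the homology of the latter is polynomial on even generators over the group ring of $\BZ_{(p)}$. So $H_*(\Omega^\infty Y;k)$ is an even integral domain. It is the associated graded ring of $\pi_0Z/\m$ for the exhaustive Atiyah-Hirzebruch filtration, and hence $\pi_0Z/\m$ is a domain. The idempotent is therefore 0 or 1. It is 0 because the augmentation $Z\to E$ sends $M([1])$ to $M(1)=0$.

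 An extension of $x$ over $Y$ is adjoint to an $E$-algebra map $Z\to E$ taking $[1]$ to $x$. So $M(x)\in\m$. By \eqref{sign}, $M(x)$ is 0 or $-1$, and we conclude that $M(x)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
 Surjectivity is Proposition \ref{prop:onto}. Together with \eqref{sign}, it also gives the statement on the index at $p=2$. Since $k^\times$ is divisible, every class in the first factor of \eqref{split} extends over $H\BZ_{(p)}$, and hence over $Y$. It remains to extend classes in $\pi_j\CF$.

 Let $\CB$ be the function spectrum of maps from $BP$ to $\CF$. It is a $BP$-module, and its homotopy in nonnegative degrees is $B=B(\CF)$. Restriction along the unit is a map $\CB\to\CF$ that is surjective on homotopy groups. Consider the exact sequence
 \[
  \Hom_A(BP_*Y,B)_j\to B_j\to H^1\Hom_A(\overline\CL,B)_j
 \]
 whose first map evaluates at 1. By Proposition \ref{prop:ext}, the first map is surjective if $(p,j)\ne(2,0)$. In the remaining case its image has index at most two.

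 Let $b\in B_j$ be the value at 1 of an $A$-linear map $BP_*Y\to B$. The obstructions to realizing this by a $BP$-module map $\Sigma^jBP\wedge Y\to\CB$ are the differentials in the universal coefficient spectral sequence \cite[IV.4--5]{EKMM}. They lie in subquotients of
 \[
  \Ext^s_A(BP_*Y,B)_{j+s-1}=H^s\Hom_A(\overline\CL,B)_{j+s-1},\qquad s\ge2,
 \]
 and these groups vanish by Proposition \ref{prop:ext}. The composite
 \[
  \Sigma^jY\to\Sigma^jBP\wedge Y\to\CB\to\CF
 \]
 then extends the image of $b$ in $\pi_j\CF$.

 If $(p,j)\ne(2,0)$, it follows that every class in the kernel of $\ell$ extends over $Y$. If $(p,j)=(2,0)$, the classes that extend form a subgroup of index at most two in that kernel. By Lemma \ref{lem:easy} this subgroup is contained in the kernel of $\rho$, which has index two, so the two are equal.
\end{proof}

\begin{ex}
 Let $n=1$, so that $R=\BW(k)$ and $Y=H\BZ_{(p)}$. Then $\rho(x)=x^p/\sigma(x)$, where $\sigma$ is the Frobenius automorphism. Its kernel consists of the Teichm\"uller lifts, in agreement with the computation of strict units in \cite{BSY}. At $p=2$, the unit $-1$ has logarithm zero but does not extend over $Y$.
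\end{ex}

\begin{rmk}
 Over an arbitrary perfect field, the map to the $E$-theory of an algebraic closure is injective on homotopy groups and commutes with $\ell$ and $\rho$. The kernels in Theorem \ref{thm:main} then consist of the classes that extend over $Y$ after this base change.
\end{rmk}

\section{Modular units and the kernel at height 2}
\label{sec:two}

We turn to the setting of \cite{Zhu}. From now on $n=2$, $k=\overline\BF_p$, and $\BG$ is the formal group of the universal deformation $\CC/R$ of a supersingular elliptic curve $C_0/k$. By the Serre-Tate theorem \cite[Theorem 2.9.1]{KM}, each $\Psi_H$ extends to an isogeny $\CC_D\to\psi_H^*\CC$. The operation $\phi\ce\psi_{\BG[p]}$ is an automorphism of $R$, since $\BG/\BG[p]\cong\BG$ is again a universal deformation. We have
\begin{equation}\label{rho2}
 \rho(x)=\frac{x^p\,\phi(x)}{\prod_{\#H=p}\psi_H(x)}.
\end{equation}

\subsection{Reduction modulo $p$}

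We first measure the size of the kernel. The statement and its proof are analogous to those for Coleman's norm-invariant power series \cite{Coleman}.

\begin{prop}
 Reduction modulo $p$ gives an exact sequence
 \[
  1\to1+p\BZ_p\to\ker\rho\to k\lb u_1\rb^\times\to1.
 \]
\end{prop}

\begin{proof}
 Modulo $p$, the scheme of subgroups of order $p$ has two components \cite[13.4]{KM}. One is the graph of Frobenius, and the other is purely inseparable of degree $p$ over the base. Hence $\sum_{\#H=p}\psi_H(y)\equiv y^p$ modulo $p$. For $r\ge1$, \eqref{rho2} then gives
 \[
  \rho(1+p^ry)\equiv1+p^r\big(\phi(y)-y^p\big)\mod p^{r+1}.
 \]
 The map $y\mapsto\phi(y)-y^p$ is bijective on $u_1k\lb u_1\rb$, where the $p$'th power is topologically nilpotent. On $k$ it is $y\mapsto y^{p^2}-y^p$, which is surjective with kernel $\BF_p$. Also $\rho$ is trivial on $\BZ_p^\times$. By successive approximation, $\rho$ maps $1+pR$ onto itself with kernel $1+p\BZ_p$. Since $\rho(R^\times)\subset1+pR$, every coset of $1+pR$ in $R^\times$ meets $\ker\rho$.
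\end{proof}

\subsection{Modular forms in the kernel}

A function $\theta$ on $\BG$, possibly with a pole at the origin, is \emph{norm coherent} if for every $H$
\begin{equation}\label{coherent}
 (\Psi_H^*\psi_H^*\theta)(z)=\prod_{Q\in H}\theta(z+Q).
\end{equation}
Norm-coherent coordinates exist by \cite{Ando95,ZhuNorm}. As in \cite[Section 4.1]{Zhu}, we take $u$ to be one. Then $\alpha_H=\prod_{0\ne Q\in H}u(Q)$ exactly, and so
\begin{equation}\label{prodalpha}
 \prod_{\#H=p}\alpha_H=\alpha_{\BG[p]}.
\end{equation}

Let $N>3$ be prime to $p$. Write $\MF\big(\Gamma_1(N)\big)$ for the graded ring of modular forms of level $\Gamma_1(N)$ over $\BZ[1/N]$, with poles allowed at the cusps. Write $\CM_N$ for the open modular curve of this level over $\BQ$. A point $P\in C_0(k)$ of order $N$ lifts uniquely to an $N$-torsion point of $\CC$, again denoted by $P$. Uniqueness of such lifts gives
\begin{equation}\label{PsiP}
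 \Psi_H(P)=\psi_H^*P.
\end{equation}
The homomorphism of \cite[Proposition 2.8]{Zhu} is
\[
 \beta_P\colon\MF\big(\Gamma_1(N)\big)\to R,\qquad f\mapsto f(\CC,P,du),
\]
where $du$ stands for the invariant differential that agrees with $du$ at the origin.

\begin{thm}\label{thm:forms}
 Let $f\in\MF\big(\Gamma_1(N)\big)$ have weight $w$, and suppose that $\beta_P(f)\in R^\times$. Then $\ell\big(\beta_P(f)\big)=0$ if and only if $f$ has no zeros on the upper half plane. In particular, $\beta_P$ maps all of $\MF\big(\Gamma_1(N)\big)^\times$ into the kernel of $\ell$.
\end{thm}

The ``if'' part refines the calculation with Tate curves in \cite[proof of Theorem 4.13]{Zhu}. It reflects the distribution relations for Siegel units \cite{KL}. The converse is a maximum principle.

\begin{proof}
 For a finite subgroup $H$ of $p$-power order in an elliptic curve $C$, let $f_H$ be the pullback of $f(C/H,P\bmod H)$ along $C\to C/H$, a section of $\omega_C^w$. The expression
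 \[
  \rho_f\ce\frac{f^p\,f_{C[p]}}{\prod_{\#H=p}f_H}
 \]
 has weight zero, and so defines a rational function on $\CM_N$. By \eqref{PsiP}, the value of $f_H$ on $(\CC,P)$ is $\alpha_H^w\,\psi_H(\beta_Pf)\,du^w$. By \eqref{rho2} and \eqref{prodalpha}, it follows that $\rho(\beta_Pf)=\rho_f(\CC,P)$. Over the fraction field of $R$, the pair $(\CC,P)$ lies above the generic point of $\CM_N$. In view of \eqref{sign}, $\ell(\beta_Pf)=0$ is therefore equivalent to $\rho_f=\pm1$.

 Suppose that $f$ has no zeros. For $(a,b)\in(\BZ/N)^2$ of order $N$, let $f_{a,b}(q)$ be the value of $f$ on the Tate curve with parameter $q^N$, with the point $\zeta_N^bq^a$ and the canonical differential. The subgroups of order $p$ are generated by $\zeta_p$ and by the elements $(\zeta_p^iq^{1/p})^N$. The subgroups $\langle\zeta_p\rangle$ and $C[p]$ each contribute a factor $p^w$, and these cancel. So the corresponding expansion of $\rho_f$ is
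 \[
  \frac{f_{a,b}(q)^p}{f_{a,pb}(q^p)}\cdot\frac{f_{pa,pb}(q)}{\prod_{i=1}^pf_{pa,b}(\zeta_p^iq^{1/p})}.
 \]
 As $f$ is defined over $\BQ$, the series $f_{a,pb}$ is conjugate to $f_{a,b}$ under $\zeta_N\mapsto\zeta_N^p$, and likewise with $pa$ in place of $a$. Both fractions therefore have order zero in $q$. Thus $\rho_f$ has neither zeros nor poles on the compactified curve, and it is a rational constant. Take $b=0$, and let $c_aq^{m_a}$ be the leading term of $f_{a,0}$. Then
 \begin{equation}\label{constant}
  \rho_f=(-1)^{(p-1)m_{pa}}\,(c_a/c_{pa})^{p-1}.
 \end{equation}
 The product over $a\in(\BZ/N)^\times$ shows that $\rho_f$ is a root of unity. Hence $\rho_f=\pm1$.

 Conversely, suppose that $\rho_f$ is constant. Let $e(C,P')\ge0$ be the order of $f$ at a complex point $(C,P')$ of $\CM_N$. The Hecke correspondences on $\CM_N$ are \'etale, so
 \[
  p\,e(C,P')+e(C,pP')=\sum_{\#H=p}e(C/H,P'\bmod H).
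 \]
 Let $e(C)$ be the sum of the $e(C,P')$ over all points $P'$ of order $N$. Then $(p+1)\,e(C)=\sum_He(C/H)$, and $e(C)$ vanishes for all but finitely many $C$. If its maximum were positive, the curves attaining it would form a nonempty finite set closed under $p$-isogenies. This is impossible, because $j(p^rz)\to\infty$ as $r\to\infty$ for any $z$ in the upper half plane. So $f$ has no zeros.
\end{proof}

\begin{ex}\label{ex:delta}
 For $f=\Delta$ we have $c_a=1$ and $m_a=N$. At $p=2$, \eqref{constant} gives $\rho(\beta_P\Delta)=-1$ (cf.~\cite[Example 4.8]{Zhu}). So the discriminant represents the nontrivial coset in Theorem \ref{thm:main}. It has logarithm zero, but it does not extend over $\BPn1$.

 At level 4 there are forms $a_1$ and $a_2$, of weights 1 and 2, with $\Delta=a_1^2a_2^4(a_1^2-16a_2)$ \cite[Example 2.1]{Zhu}. By Theorem \ref{thm:forms}, each of $a_1$, $a_2$, and $a_1^2-16a_2$ has logarithm zero at every odd prime. None of them has vanishing Serre derivative, and $a_1$ has nontrivial Nebentypus character.
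\end{ex}

\subsection{Density of modular units}

Letting the level vary, we obtain the whole kernel.

\begin{thm}\label{thm:dense}
 Let $G\subset R^\times$ be the subgroup generated by the Teichm\"uller lifts of $k^\times$ and the elements $\beta_P(f)$, where $P\in C_0(k)$ has any order $N>3$ and $f\in\MF\big(\Gamma_1(N)\big)^\times$. The kernel of $\ell\colon R^\times\to R$ is the closure of $G$ in the $\m$-adic topology.
\end{thm}

Note that every point of $C_0(k)$ has finite order prime to $p$. The proof has three steps. We write each element of $\ker\rho$ as the value at the origin of a norm-coherent function. We show that this value depends continuously on the reduction of the function. We then approximate the reduction by elliptic functions.

\begin{lem}\label{lem:theta}
 For every $x\in\ker\rho$ there is a norm-coherent $\theta\in R\lb u\rb^\times$ with $\theta(0)=x$.
\end{lem}

\begin{proof}
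 The spectrum $\BPn1$ is the summand of $ku_{(p)}$ that contains the unit \cite{JW}. So Theorem \ref{thm:main} gives a map $\chi\colon ku\to\gl_1E$ with $\chi(1)=x$. Let $L$ be the tautological line bundle, and put $\theta\ce\chi(L)\in E^0(\CPinf)^\times$. Then $\theta(0)=x$.

 Let $H^*$ be the Pontryagin dual of $H$. The operation $\psi_H$ is obtained by restricting the total power operation along the regular representation $H^*\to\Sigma_{\#H}$, and then applying the map $E^0BH^*\to D$ given by the level structure \cite{Ando95,AHS}. On units, the total power operation is the structure map of the infinite loop space $\Omega^\infty\gl_1E$. The corresponding structure map of $\Omega^\infty ku$ sends $L$ to its tensor product with the permutation representation. Since $\Omega^\infty\chi$ is an infinite loop map, the power operation takes $\theta$ to
 \[
  \chi\Big(\bigoplus_{Q\in H}L\otimes L_Q\Big)=\prod_{Q\in H}\chi(L\otimes L_Q)\in E^0(BH^*\times\CPinf),
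 \]
 where $L_Q$ is the line bundle of the character $Q$ of $H^*$. Over $D$, the factor $\chi(L\otimes L_Q)$ becomes $\theta(z+Q)$. This is \eqref{coherent}.
\end{proof}

The next lemma is Coleman's contraction argument \cite{Coleman}. For its relation to norm coherence, see \cite{Walker,Zhao}.

\begin{lem}\label{lem:cont}
 Let $s\ge1$ and $d\ge(s+1)p^{2s}$. If $\theta\in R\lb u\rb^\times$ is norm coherent and $\theta\equiv1$ modulo $(\m,u^d)$, then $\theta(0)\equiv1$ modulo $\m^{s+1}$.
\end{lem}

\begin{proof}
 Write $\theta=gh$ with $g\equiv1$ modulo $\m$ and $h\equiv1$ modulo $u^d$. By \eqref{coherent},
 \[
  \psi_{\BG[p^s]}\big(\theta(0)\big)=\prod_{Q\in\BG[p^s]}g(Q)\cdot\prod_{Q\in\BG[p^s]}h(Q).
 \]
 The trace along $[p]\colon\BG\to\BG$ vanishes modulo $\m$, where $[p]$ is purely inseparable. So for $r\ge1$, the norm along $[p]$ carries $1+\m^rR\lb u\rb$ into $1+\m^{r+1}R\lb u\rb$. The first product is the value at 0 of the $s$-fold norm of $g$, and hence lies in $1+\m^{s+1}$. On $\BG[p^s]$ the function $u^{p^{2s}}$ vanishes modulo $\m$, so $h\equiv1$ modulo $\m^{s+1}$ there. Thus the second product also lies in $1+\m^{s+1}$. As $\psi_{\BG[p^s]}$ is an automorphism of $R$, the lemma follows.
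\end{proof}

\begin{cstr}[{cf.~\cite[Section 1]{Kato}}]\label{cstr}
 Given $d>1$ prime to $p$, fix a power $c>1$ of $p$ with $c\equiv1$ modulo $d$. Put $e\ce d(c^2-1)$, which is prime to $p$. Let $T$ be a point of exact order $d$ on an elliptic curve over a $\BZ[1/d]$-scheme. Locally on the base there is a function $F$ with divisor $d(T)-d(O)$, unique up to a unit. Its norm $[c]_*F$ has the same divisor. The function
 \[
  \Phi_T\ce F^{c^2}/[c]_*F
 \]
 does not depend on the choice of $F$. So it is defined globally and commutes with base change, and its divisor is $e(T)-e(O)$. The leading term of $\Phi_T$ at $O$ is a nowhere vanishing section of $\omega^{-e}$, that is, an invertible modular form $f_d$ of weight $-e$. Norms along isogenies commute with $[c]_*$. Hence every isogeny $\Psi$ of $p$-power degree satisfies $\Psi_*\Phi_T=\Phi_{\Psi(T)}$.

 Now let $T\in C_0(k)$ have order $d$, and lift it to $\CC$. Write $e_T$ for the integer $e$ above. By the last identity and \eqref{PsiP}, the expansion of $\Phi_T$ on $\BG$ is norm coherent. So is
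 \[
  \theta_T\ce u^{e_T}\Phi_T\in R\lb u\rb^\times.
 \]
 We have $\theta_T(0)=f_d(\CC,T,du)$, which belongs to $G$. (If $d\le3$, write $T$ as a multiple of a point of order $N>3$ and pull $f_d$ back to level $N$.)
\end{cstr}

\begin{proof}[Proof of Theorem \ref{thm:dense}]
 The kernel of $\ell$ is closed, because $\rho$ is continuous. It contains $G$ by Theorem \ref{thm:forms}. By \eqref{sign} and Example \ref{ex:delta}, it is generated by $\ker\rho$ and $\beta_P(\Delta)$. So it suffices to approximate a given $x\in\ker\rho$ by elements of $G$. Choose $\theta$ as in Lemma \ref{lem:theta}.

 Let $\Theta\subset R\lb u\rb^\times$ be the group generated by the Teichm\"uller lifts and the functions $\theta_T$ of Construction \ref{cstr}. Its elements are norm coherent, and their values at 0 lie in $G$. We claim that $\Theta$ surjects onto $\big(k[u]/u^d\big)^\times$ for every $d\ge1$.

 Any element of this group is represented by a rational function $h$ on $C_0$ that is invertible at $O$. Its divisor is $\sum_{T\ne O}n_T(T)$ with $\sum n_T=0$. Let $e$ be the product of the $e_T$ over the support of this divisor. On $C_0$, the functions $h^e$ and $\prod_T\Phi_T^{n_Te/e_T}$ have the same divisor. Since $\sum n_T=0$, the second is the reduction of $\prod_T\theta_T^{n_Te/e_T}$. Thus $h^e$ lies in the image of $\Theta$. This image contains $k^\times$, so the quotient by it is a $p$-group. As $e$ is prime to $p$, the element $h$ lies in the image as well. This proves the claim.

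 Given $s\ge1$, we can therefore choose $\theta'\in\Theta$ with $\theta/\theta'\equiv1$ modulo $(\m,u^d)$, where $d=(s+1)p^{2s}$. By Lemma \ref{lem:cont}, $x=\theta(0)$ is congruent modulo $\m^{s+1}$ to $\theta'(0)\in G$.
\end{proof}

\end{document}
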